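\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\begin{document}
\title[Nodal domains beyond the square root]{Quantum ergodicity and nodal domains on hyperbolic surfaces: beyond the square root}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On any closed hyperbolic surface with a reflection, we prove that almost all even or odd eigenfunctions of frequency $t$ have at least $t^{1/2+c}$ nodal domains, where $c>0$ is an absolute constant. This holds in spectral windows of length one, and the surface need not be arithmetic. The same lower bound follows for almost all Dirichlet and Neumann eigenfunctions of compact Coxeter polygons.

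The main step is the lower bound $t^{-1/4+c}$ for the $L^1$-norm of the Cauchy data on the mirror, along every quantum ergodic sequence. The dispersive estimate alone stops at the exponents $1/2$ and $-1/4$. We go past them using the curvature of the hyperbolic distance function and Bourgain's projection theorem.
\end{abstract}
\maketitle

\section{Introduction}
Let $M=\Gamma\backslash\mathbb H$ be a closed oriented hyperbolic surface. Let $\sigma$ be an orientation reversing isometric involution of $M$ that has a fixed point. We fix a component $\ell$ of its fixed set, which is a simple closed geodesic, and call it the mirror.

Throughout, $\phi$ is a real $L^2$-normalized eigenfunction, $-\Delta\phi=(1/4+t_\phi^2)\phi$, which is either even or odd under $\sigma$. Half of its Cauchy data on $\ell$ vanishes. We denote the other half by
\[
f_\phi=\phi|_\ell\quad(\phi\text{ even}),\qquad f_\phi=t_\phi^{-1}\partial_n\phi|_\ell\quad(\phi\text{ odd}).
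\]

\subsection{Number of nodal domains}
Let $N(\phi)$ be the number of components of $\{\phi\neq0\}$. The percolation model of \cite{BS} predicts that $N(\phi)$ has order $t_\phi^2$. The known lower bounds in the presence of a reflection come from the observation of Ghosh, Reznikov and Sarnak \cite{GRS} that sign changes of $f_\phi$ create nodal domains.

For even Hecke--Maass forms on the modular surface, the number of nodal domains that meet a long compact segment of the mirror was shown in \cite{GRS} to exceed $t_\phi^{1/12-\epsilon}$ under the Lindel\"of Hypothesis. Jung \cite{Jung} proved the bound $t_\phi^{1/8-\epsilon}$ for almost all forms in windows of length $T^{1/3}$, and Zenz \cite{Zenz} proved $t_\phi^{1/6-\epsilon}$ for all forms. Ki \cite{Ki} obtained $t_\phi^{1-\epsilon}$ conditionally. Each of these results uses Hecke operators.

On closed negatively curved surfaces with a separating reflection, Jung and Zelditch \cite{JZ} proved that $N(\phi)\to\infty$ along a subsequence of density one. Zelditch \cite{Zel} improved this to a small power of $\log t_\phi$. See \cite{JJ} for the full sequence under quantum unique ergodicity. Our main result is the following.

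\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. Fix $M$, $\sigma$, and an orthonormal basis of $L^2(M)$ consisting of real eigenfunctions, each even or odd. As $T\to\infty$, all but $o(T)$ members of the basis with $T\le t_\phi\le T+1$ satisfy
\[
N(\phi)\ge t_\phi^{1/2+c}.
\]
\end{theorem}
The window contains $\asymp T$ eigenfunctions. By unfolding, we also obtain a result for a family of chaotic billiards.

\begin{corollary}\label{polygon}
Let $\Omega\subset\mathbb H$ be a compact polygon whose angles are of the form $\pi/m$, with integers $m\ge2$. In any real orthonormal basis of Dirichlet or of Neumann eigenfunctions of $\Omega$, a subsequence of density one satisfies $N(\phi)\gg_\Omega t_\phi^{1/2+c}$.
\end{corollary}

\begin{remark}
We do not reach the conjectured orders, which are $t_\phi$ for the sign changes of $f_\phi$ and $t_\phi^2$ for $N(\phi)$. The constant $c$ comes from a compactness argument, and we do not compute it.
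\end{remark}

\subsection{$L^1$ restrictions}
We call a sequence of eigenfunctions with $t_\phi\to\infty$ \emph{quantum ergodic} if
\[
\langle \mathrm{Op}_{1/t_\phi}(a)\phi,\phi\rangle\to\int_{S^*M}a\,d\omega\qquad(a\in C_0^\infty(T^*M)),
\]
where $\omega$ is the Liouville probability measure. As in \cite{GRS,Jung}, we detect sign changes through a lower bound for the $L^1$-norm on the mirror. The bound used in \cite{Jung} is $t_\phi^{-3/8-\epsilon}$, and it comes from amplification.

\begin{theorem}\label{L1}
There is an absolute constant $c>0$ such that every quantum ergodic sequence of even or odd eigenfunctions on $M$ satisfies
\[
\int_\ell|f_\phi|\ge t_\phi^{-1/4+c}
\]
for all but finitely many of its terms.
\end{theorem}
By \cite{Lin}, this applies to the entire sequence of even or odd Hecke--Maass forms on a closed congruence surface with a reflection.

\subsection{A bilinear oscillatory integral}
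Suppose that $\Phi_{xy}\ne0$, and that $u$ and $v$ have $L^1$-norm one and are bounded by $t^{1/2}$. Then both the trivial estimate and H\"ormander's $L^2$ estimate give $\iint e^{it\Phi}uv\ll1$. The exponent $-1/4$ comes from this coincidence, and the gain in Theorem \ref{L1} comes from the next statement.

\begin{theorem}\label{osc}
There is an absolute constant $c_0>0$ with the following property. Let $\Phi$ be real and smooth near $[0,1]^2$, with
\begin{equation}\label{curv}
\Phi_{xy}\neq0,\qquad \partial_x\partial_y\log|\Phi_{xy}|\ne0
\end{equation}
everywhere. Let $t\ge t_0(\Phi)$. Assume that $u$ and $v$ are functions on $[0,1]$, each of which satisfies
\begin{equation}\label{hyp}
\|u\|_\infty\le t^{1/2+c_0},\qquad \int_I|u|\le t^{c_0}|I|^{1/2}\quad\text{for all intervals $I$ with }|I|\ge t^{-1/10}.
\end{equation}
Then
\[
\left|\iint e^{it\Phi(x,y)}u(x)v(y)\,dx\,dy\right|\le t^{-c_0}.
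\]
\end{theorem}

\begin{remark}
The conclusion is false for $\Phi=xy$, as one sees by concentrating $u$ and $v$ near an arithmetic progression of step $(2\pi/t)^{1/2}$.

Theorem \ref{osc} belongs to the family of nonlinear uncertainty principles, for which see Bourgain and Dyatlov \cite{BD} and the recent work of Cohen and Dyatlov \cite{CD}. We do not claim the principle as new, but we prove the form that we need. The passage through additive energy follows Dyatlov and Zahl \cite{DZ}, and the linearization that leads to Bourgain's theorem is as in \cite{Shm}.
\end{remark}

\section{Outline of the proof and preliminary results}
Write $t=t_\phi$ and $f=f_\phi$. In this section we show that a frequency truncation $w$ of $f$ is almost fixed by explicit operators $\K_s$, which carry waves from the mirror back to the mirror in time $s$. Suppose now that $\|f\|_1$ is about $t^{-1/4}$. By comparing two times of opposite signs, we show in \S\ref{sec:L1} that $w$ cannot concentrate on short intervals. The relation $\langle\K_sw,w\rangle\gg1$ then contradicts Theorem \ref{osc}, which is proved in \S\ref{sec:osc}. Nodal domains are counted in \S\ref{sec:nodal}.

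We use Egorov's theorem for bounded times and the semiclassical calculus \cite{Zw}. We also use the following result, in which $\N_\delta$ is the $\delta$-covering number and $\pi_e$ is the orthogonal projection to the direction $e$.

\begin{lemma}[Bourgain \cite{Bou}, in the form of {\cite[Theorem 1]{He}}]\label{bourgain}
For $0<b<1$ and $\kappa>0$, there is $\epsilon>0$ such that the following holds for small $\delta$. Let $A\subset[0,1]^2$, and let $\lambda$ be a probability measure on directions. Assume that $\N_\delta(A)\ge\delta^{-2b+\epsilon}$, and that all balls of radius $r\ge\delta$ satisfy
\[
\N_\delta(A\cap B_r)\le\delta^{-\epsilon}r^\kappa\N_\delta(A),\qquad \lambda(B_r)\le\delta^{-\epsilon}r^\kappa.
\]
Then for $e$ outside a set of $\lambda$-measure $\delta^\epsilon$, every $A'\subset A$ with $\N_\delta(A')\ge\delta^\epsilon\N_\delta(A)$ satisfies $\N_\delta(\pi_eA')\ge\delta^{-b-\epsilon}$.
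\end{lemma}

\subsection{The collar of the mirror}
Let $L$ be the length of $\ell$. Near $\ell$ the metric is $d\rho^2+\cosh^2\rho\,dx^2$, where $x\in\mathbb R/L\mathbb Z$, and $\sigma$ is $\rho\mapsto-\rho$. We fix the parity of $\phi$. Put $Ru=u|_\ell$ in the even case and $Ru=t^{-1}\partial_\rho u|_\ell$ in the odd case, so that $f=R\phi$. Let
\[
\|u\|_*=t^{-1}\|(\Delta+\tfrac14+t^2)u\|.
\]
Norms without a subscript are $L^2$-norms. The next lemma is an elementary form of the relation between interior and Cauchy data in \cite{CTZ}.

\begin{lemma}\label{collar}
Let $q\in C_0^\infty(-1,1)$ be nonnegative and nonzero, and let $Q=q(D_x/t)$. For smooth $u$ on $M$ and large $t$,
\begin{equation}\label{trace}
\|QRu\|\ll\|u\|+\|u\|_*.
\end{equation}
Moreover, there are nonnegative nonzero functions $\chi\in C_0^\infty(\mathbb R)$ and $p\in C_0^\infty(-1,1)$ such that $A=\chi(\rho)p(D_x/t)$ satisfies
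\begin{equation}\label{pair}
\langle Qf,Ru\rangle=\langle A\phi,u\rangle+O(\|u\|_*+t^{-1}\|u\|).
\end{equation}
\end{lemma}
\begin{proof}
Take $\chi$ even and supported in the collar. We may assume that $u$ has the parity of $\phi$. Expand $\sqrt{\cosh\rho}\,u=\sum_kv_k(\rho)e^{ikx}$, where $k\in(2\pi/L)\mathbb Z$. Then
\[
v_k''+\Big(t^2-\frac{k^2+1/4}{\cosh^2\rho}\Big)v_k=F_k,\qquad \sum_k\|F_k\|^2\ll t^2\|u\|_*^2.
\]
For $k/t$ in the support of $q$, the function $\xi(\rho)=(1-k^2/(t\cosh\rho)^2)^{1/2}$ is bounded below. Let $P_k$ be the solution of the homogeneous equation that has the given parity and satisfies $RP_k=1$. By the Liouville--Green approximation, $P_k$ is within $O(1/t)$ of
\[
\Big(\frac{\xi(0)}{\xi(\rho)}\Big)^{1/2}\cos\Big(t\int_0^\rho\xi\Big)\qquad\text{or}\qquad(\xi(0)\xi(\rho))^{-1/2}\sin\Big(t\int_0^\rho\xi\Big).
\]
Hence $\int\chi P_k^2=p_0(k/t)+O(1/t)$, with $p_0$ smooth and positive on $(-1,1)$. Variation of constants gives
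\[
v_k=\widehat{Ru}(k)P_k+O(t^{-1}\|F_k\|).
\]
Thus $|\widehat{Ru}(k)|\ll\|v_k\|+t^{-1}\|F_k\|$, which proves \eqref{trace}. Taking $p=q/p_0$ and applying Parseval's identity gives \eqref{pair}.
\end{proof}

Let $P=\sqrt{-\Delta-1/4}$. Its eigenvalues are nonnegative, except for finitely many imaginary ones. If $E_j$ is the spectral projector for $j\le|P-t|<j+1$, then \eqref{trace} gives
\begin{equation}\label{band}
\|QRE_j\|\ll(1+j)^2.
\end{equation}

From now on $\phi$ runs through a quantum ergodic sequence of fixed parity. We have $A\phi=\mathrm{Op}_{1/t}(a)\phi+o(1)$, where $a\in C_0^\infty(T^*M)$ agrees with the symbol of $A$ near $S^*M$. Its mean $\bar a=\int a\,d\omega$ is positive.

Fix an even $q$, and put $w=Qf$. By \eqref{pair} with $q^2$ in place of $q$ and with $u=\phi$, and because $Q$ is bounded on $L^1$,
\begin{equation}\label{wsize}
\|w\|\asymp1,\qquad\|w\|_1\ll\|f\|_1.
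\end{equation}

\subsection{Return operators}
Fix an even nonnegative $\tilde q\in C_0^\infty(-1,1)$ that equals one on the support of $q$, and let $\tilde Q=\tilde q(D_x/t)$. Fix an even nonnegative $\eta\in C_0^\infty(-1,1)$ with integral one, and let $\eta_S(v)=S^{-1}\eta(v/S)$ for $S\ge1$. With $\hat\eta(r)=\int\eta(v)e^{irv}dv$, define
\begin{gather*}
h_s(r)=e^{is(r-t)}\hat\eta(S(r-t))+e^{-is(r+t)}\hat\eta(S(r+t)),\\
\K_s=\bar a^{-1}QR\,h_s(P)R^*\tilde Q.
\end{gather*}

\begin{lemma}\label{return}
Given $\epsilon>0$, there is $S$ such that for all large $t$ and all $|s|\le\log t$,
\[
\|\K_sw-w\|\le\epsilon.
\]
Moreover $\|\K_s\|\ll1$, with a constant that does not depend on $S$.
\end{lemma}
\begin{proof}
For fixed $S$ and large $t$, we have on the spectrum of $P$
\begin{equation}\label{hbound}
|h_s(r)|+St^{-1}|r^2-t^2||h_s(r)|\ll(1+|r-t|)^{-10},
\end{equation}
with a constant independent of $S$. Together with \eqref{band}, this bounds $\|\K_s\|$.

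Let $b\in L^2(\ell)$ be a unit vector, and let $u=h_s(P)^*R^*Qb$. By \eqref{band} and \eqref{hbound}, $\|u\|\ll1$ and $\|u\|_*\ll1/S$. Since $\tilde Qw=w$, \eqref{pair} gives
\[
\bar a\langle\K_sw,b\rangle=\langle Qf,Ru\rangle=\langle QRh_s(P)A\phi,b\rangle+O(1/S)+o(1).
\]
It remains to show that $QRu_1$ is small, where $u_1=h_s(P)A\phi-\bar a\phi$. By \eqref{hbound}, $\|u_1\|_*\ll1/S$.

The second term of $h_s$ is negligible, and so is the effect of replacing the imaginary eigenvalues of $P$ by zero. After this replacement $e^{is(P-t)}$ is unitary and fixes $\phi$. Therefore, uniformly in $s$,
\[
\|u_1\|=\Big\|\int\eta_S(v)e^{ivP}\mathrm{Op}_{1/t}(a)e^{-ivP}\phi\,dv-\bar a\phi\Big\|+o(1).
\]
By Egorov's theorem and quantum ergodicity, this tends to the $L^2(\omega)$-distance between $\bar a$ and the $\eta_S$-average of $a$ along the geodesic flow. That distance tends to zero as $S\to\infty$, by the mean ergodic theorem. We conclude by \eqref{trace}.
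\end{proof}

Let $z(x)$, $x\in\mathbb R$, be a unit speed lift of $\ell$ to $\mathbb H$, and let $d_\gamma(x,y)=d(z(x),\gamma z(y))$.

\begin{lemma}\label{kernel}
For $S+1\le|s|\le\frac15\log t$ and $\pm s>0$, the kernel of $\K_s$ is
\[
t^{1/2}e^{-|s|/2}\sum_{\gamma\in\Gamma}a_{s,\gamma}(x,y)e^{\mp itd_\gamma(x,y)}+O_S(t^{-3/10}).
\]
Each $a_{s,\gamma}$ and each of its derivatives is $O_S(1)$. On the support of $a_{s,\gamma}$,
\begin{equation}\label{support}
\big|d_\gamma-|s|\big|\le S,\qquad|\partial_xd_\gamma|,\ |\partial_yd_\gamma|\le1-\epsilon_0,
\end{equation}
where $\epsilon_0>0$ depends only on $\tilde q$.
\end{lemma}
\begin{proof}
We have $h_s(r)=\int g(v)e^{irv}dv$, where $g$ is even and $g(v)=\eta_S(v-|s|)e^{\mp itv}$ for $v>0$. By the inversion formula for the Selberg transform, the kernel of $h_s(P)$ is $\sum_\gamma k(d(z,\gamma z'))$, with
\[
k(d)=-\frac1{\sqrt2\,\pi}\int_d^\infty\frac{g'(v)\,dv}{\sqrt{\cosh v-\cosh d}}.
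\]
This vanishes for $d>|s|+S$, and it is negligible together with its derivatives for $d\le1/2$. For $d\geq1/2$, the expansion at the endpoint $v=d$ gives
\[
k(d)=c_\pm t^{1/2}(\sinh d)^{-1/2}\eta_S(d-|s|)e^{\mp itd}+O_S(t^{-1/2}).
\]
The error bound is preserved by $t^{-1}\partial_d$. So in the odd case, the normal derivatives only multiply the main term by a smooth bounded factor.

All derivatives of $d_\gamma$ are bounded where $d_\gamma\ge1/2$. Hence $Q$ and $\tilde Q$ multiply the main term by $q(\partial_xd_\gamma)\tilde q(\partial_yd_\gamma)$, with an error $O_S(t^{-1/2})$ that decays rapidly away from its support. Only $O_S(e^{|s|})=O_S(t^{1/5})$ terms are nonzero near any given $(x,y)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{phase}
There is $d_0=d_0(\epsilon_0)\ge1$ such that, if $s\ge S+d_0$ and $a_{s,\gamma}\not\equiv0$, then $d_\gamma$ is smooth and satisfies \eqref{curv} on all of $\mathbb R^2$.
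\end{lemma}
\begin{proof}
By \eqref{support}, $\gamma$ does not preserve the line $z(\mathbb R)$. Since $\ell$ is simple and closed, this line and its image under $\gamma$ are at a distance $D>0$. Let $\Lambda=\cosh D$. After translating the variables and possibly reversing $y$, the function $d=d_\gamma$ satisfies
\[
\cosh d=\Lambda\cosh x\cosh y-\sinh x\sinh y\ge(\Lambda-1)\cosh x\cosh y.
\]
Put $X=\tanh x$ and $Y=\tanh y$. Differentiation gives
\begin{gather*}
d_{xy}=-\frac{(\Lambda^2-1)\cosh x\cosh y}{\sinh^3d},\qquad
\sqrt{(1-d_x^2)(1-d_y^2)}=\frac{(\Lambda^2-1)\cosh x\cosh y}{\sinh^2d}\le\frac{(\Lambda+1)\cosh d}{\sinh^2d},\\
\partial_x\partial_y\log|d_{xy}|=\frac{3\cosh^2x\cosh^2y}{\sinh^4d}\big(\Lambda^3-\Lambda+2XY-\Lambda X^2-\Lambda Y^2\big).
\end{gather*}
At a point of the support we have $d\ge d_0$, and the square root is at least $\epsilon_0$. This forces $\Lambda\ge3$ when $d_0$ is large. The last bracket then exceeds $\Lambda^3-3\Lambda-2>0$ everywhere.
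\end{proof}

\section{The bilinear estimate}\label{sec:osc}
In this section we prove Theorem \ref{osc}. If it fails, there is a sequence of counterexamples $(\Phi,t,u,v)$ with $c_0\to0$. We may take $t$ so large that every constant below which depends on $\Phi$ is $t^{o(1)}$. We write $X\lessapprox Y$ for $X\le t^{o(1)}Y$, and $X\approx Y$ if also $Y\lessapprox X$.

Let $\mu=|u|\,dx$ and $\nu=|v|\,dy$, and put
\[
F_I(y)=\int_Ie^{it\Phi(x,y)}u(x)\,dx,\qquad F=F_{[0,1]}.
\]
We will contradict
\begin{equation}\label{large}
\int|F|\,d\nu\gtrapprox1.
\end{equation}
By \eqref{hyp} and \eqref{large}, both $\mu$ and $\nu$ have total mass $\approx1$.

\subsection{Regularization}
For $0\le\alpha\le1/10$, consider the dyadic intervals of length $2^{-\lceil\alpha\log_2t\rceil}$, and let $I_\alpha(x)$ be the one containing $x$. Let $J\to\infty$ slowly. Sort the points $x$ by the dyadic sizes of $\mu(I_\alpha(x))$ for $\alpha=j/(10J)$, $0\le j\le J$.

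The points for which one of these masses is below $1/t$ have total mass $O(Jt^{-9/10})$. The others fall into $t^{o(1)}$ classes. We may therefore restrict $u$ to one class while keeping \eqref{large}.

Let $\D_\alpha$ be the family of intervals at level $\alpha$ that meet this class, and let $K_\alpha=\#\D_\alpha$. For $\alpha=j/(10J)$, these intervals had comparable masses before the restriction. So each has mass $\lessapprox1/K_\alpha$. Since $J\to\infty$, the same holds uniformly for all $\alpha$.

Along a subsequence, $\log K_\alpha/\log t$ converges uniformly to a nondecreasing $1$-Lipschitz function $\beta$ with $\beta(0)=0$. Thus
\begin{equation}\label{beta}
K_\alpha\approx t^{\beta(\alpha)},\qquad\mu(I)\lessapprox t^{-\beta(\alpha)}\quad(I\in\D_\alpha),\qquad\beta(\alpha)\ge\alpha/2,
\end{equation}
where the last inequality follows from \eqref{hyp}.

\subsection{Light and heavy windows}
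Fix $0<\alpha\le1/10$, and put
\[
m=t^\alpha,\qquad K=K_\alpha,\qquad\tau_0=\frac{m}{K\sqrt t}.
\]
Divide $[0,1]$ into windows $W$ of length $\asymp m/t$. Given $\tau>0$, call $W$ light if $\nu(W)\le\tau$, and heavy otherwise. Let $\nu'$ and $\nu''$ be the restrictions of $\nu$ to the light and to the heavy windows.

For $G\in C^1[0,1]$, let $\|G\|_{(m)}=\|G\|+(m/t)\|G'\|$. The Sobolev inequality gives $\sum_W\sup_W|G|^2\ll(t/m)\|G\|_{(m)}^2$. Hence, by Cauchy--Schwarz,
\begin{equation}\label{sob}
\int|G|\,d\nu'\lessapprox(\tau t/m)^{1/2}\|G\|_{(m)}.
\end{equation}

Let $I'\subset I\in\D_\alpha$ be an interval, let $x_I$ be the left endpoint of $I$, and put $G_{I'}=e^{-it\Phi(x_I,\cdot)}F_{I'}$. The function $(m/t)G_{I'}'$ is given by the same integral as $G_{I'}$, with the amplitude $im(\Phi_y(x,y)-\Phi_y(x_I,y))$. This amplitude and its $y$-derivatives are $\lessapprox1$.

To bound the $L^2$-norm of either function, insert a smooth cutoff in $y$, expand the square, and integrate by parts twice in $y$. Since $\Phi_{xy}\ne0$, the resulting kernel is $\lessapprox(1+t|x-x'|)^{-2}$. Therefore
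\begin{equation}\label{horm}
\|G_{I'}\|_{(m)}^2\lessapprox t^{-1}\int_{I'}|u|^2\lessapprox t^{-1/2}\mu(I').
\end{equation}
Summing \eqref{sob} for $G=G_I$ over $I\in\D_\alpha$, we get
\begin{equation}\label{light}
\int|F|\,d\nu'\lessapprox(\tau/\tau_0)^{1/2}.
\end{equation}

For the heavy windows we use the additive energy
\[
\E(y)=\mu^{\otimes4}\big\{|\Phi_y(x_1,y)+\Phi_y(x_2,y)-\Phi_y(x_3,y)-\Phi_y(x_4,y)|\le1/m\big\}.
\]
Cauchy--Schwarz and \eqref{beta} give $1/m\lessapprox\E(y)\lessapprox1/K$.

For $y,y_0\in W$, Taylor's formula gives
\[
F(y)=\int e^{it(y-y_0)\Phi_y(x,y_0)}e^{it\Phi(x,y_0)}u(x)\,dx+O(t^{-4/5+o(1)}).
\]
In the variable $t(y-y_0)$, we majorize the indicator of $W$ by a nonnegative function with integral $O(m)$ and with Fourier support in $[-1/m,1/m]$. Expanding the fourth power then gives $\int_W|F|^4dy\lessapprox(m/t)\E(y_0)$. By H\"older's inequality and $\|v\|_\infty\lessapprox\sqrt t$,
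\[
\int_W|F|\,d\nu\lessapprox\nu(W)\Big(\frac{\tau_0K\E(y_0)}{\nu(W)}\Big)^{1/4}.
\]
We average over $y_0\in W$ with respect to $\nu$, and sum over the heavy windows:
\begin{equation}\label{heavy}
\int|F|\,d\nu''\lessapprox(\tau_0/\tau)^{1/4}\Big(K\int\E\,d\nu\Big)^{1/4}.
\end{equation}

Take $\tau=t^{-\epsilon}\tau_0$, with $\epsilon>0$ fixed but arbitrarily small. Then \eqref{large}, \eqref{light} and \eqref{heavy} show that the energy is as large as it can be:
\begin{equation}\label{energy}
\int\E\,d\nu\gtrapprox1/K_\alpha\qquad\text{for each fixed }0<\alpha\le1/10.
\end{equation}

\subsection{Application of the projection theorem}
\begin{lemma}\label{full}
We have $\beta(\alpha)=\alpha$ for $0\le\alpha\le1/20$.
\end{lemma}
\begin{proof}
By \eqref{beta}, there are arbitrarily small $a>0$ at which $\beta'(a)$ exists and is positive. It is enough to show that $\beta$ has slope one on $[a,2a]$ for every such $a\le1/20$, because we may then repeat the argument at $3a/2$.

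Suppose instead that $b=(\beta(2a)-\beta(a))/a<1$. Since $\beta'(a)>0$ and $\beta$ is nondecreasing, there is $0<\kappa\le1/2$ with $\beta(\alpha)-\beta(a)\ge\kappa(\alpha-a)$ on $[a,2a]$. In particular $b>0$. We will contradict \eqref{energy} at $\alpha=2a$.

Put $\delta=t^{-a}$, so that $1/m=\delta^2$. For $I\in\D_a$, let $\mu_I$ be the measure $K_a\mu|_I$, rescaled affinely to $[0,1]$. By \eqref{beta},
\begin{equation}\label{local}
\mu_I(B_r)\lessapprox r^\kappa\quad(\delta\le r\le1),\qquad\mu_I(B_\delta)\lessapprox\delta^b.
\end{equation}
For $I,I'\in\D_a$, put $\theta(y)=\Phi_{xy}(x_{I'},y)/\Phi_{xy}(x_I,y)\approx1$. Consider the strips
\[
\{(p,p'):j\delta\le p+\theta(y)p'<(j+1)\delta\},\qquad j\in\mathbb Z.
\]
Let $\E_{I,I'}(y)$ be the sum of the squares of their masses under $\mu_I\times\mu_{I'}$. Each strip has mass $\lessapprox\delta^b$, so
\begin{equation}\label{trivial}
\E_{I,I'}(y)\lessapprox\delta^bK_a^2\mu(I)\mu(I')\lessapprox\delta^b.
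\end{equation}

The map $\Phi_y(x_1,y)+\Phi_y(x_2,y)$ is affine on $I\times I'$, up to an error $\lessapprox\delta^2$. An interval of length $\delta^2$ meets the images of $\lessapprox K_a$ such rectangles. Cauchy--Schwarz therefore gives
\begin{equation}\label{localize}
\E(y)\lessapprox K_a^{-3}\sum_{I,I'}\E_{I,I'}(y).
\end{equation}

Let $\epsilon$ be given by Lemma \ref{bourgain}; we may assume that $\epsilon<1$. By \eqref{hyp} and \eqref{trivial}, the pairs with $|x_I-x_{I'}|<\delta^{\epsilon/2}$ contribute $\lessapprox K_a^{-1}\delta^{b+\epsilon/4}$ to \eqref{localize}.

Fix one of the other pairs. By the second condition in \eqref{curv}, $|\partial_y\log\theta|\gtrapprox\delta^{\epsilon/2}$. Hence, by \eqref{hyp}, the normalized image of $\nu$ in the space of directions satisfies the hypothesis of Lemma \ref{bourgain}.

Sort the $\delta$-squares by the dyadic size of their mass under $\mu_I\times\mu_{I'}$. Discard the squares of mass below $\delta^3$, and the classes of total mass below $\delta^{\epsilon/2}$. This removes mass $\lessapprox\delta^{\epsilon/2}$. By \eqref{local}, each of the remaining $O(\log t)$ classes is a set $A$ as in Lemma \ref{bourgain}.

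There are $\lessapprox\delta^{-b-\epsilon/2}$ strips of mass at least $\delta^{b+\epsilon/2}$. So for $y$ outside a set of $\nu$-measure $\lessapprox\delta^\epsilon$, these strips meet only a proportion $O(\delta^\epsilon)$ of each class. Their total mass is then $\lessapprox\delta^{\epsilon/2}$, and it follows that $\E_{I,I'}(y)\lessapprox\delta^{b+\epsilon/2}$. Using \eqref{trivial} for the exceptional $y$, we conclude that
\[
\int\E\,d\nu\lessapprox K_a^{-1}\delta^{b+\epsilon/4}\approx\delta^{\epsilon/4}/K_{2a}.
\]
This contradicts \eqref{energy}.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{osc}}
By Lemma \ref{full}, $\mu(I)\lessapprox|I|$ whenever $|I|\ge t^{-1/20}$. Take $\alpha=1/40$, so that $K\approx m$ and $\tau_0\approx t^{-1/2}$. Let $\tau=m^{1/100}t^{-1/2}$. By \eqref{heavy}, the heavy windows contribute $\lessapprox m^{-1/400}$ to \eqref{large}. Hence, by Cauchy--Schwarz,
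\[
\int\sum_{I\in\D_\alpha}|F_I|^2\,d\nu'\gtrapprox1/m.
\]

Divide each $I$ into equal subintervals of length $\asymp m^{-11/10}$. Let
\[
H_I=\sum F_{I'}\overline{F_{I''}}=\sum G_{I'}\overline{G_{I''}},\qquad H=\sum_IH_I,
\]
where $(I',I'')$ runs over the pairs of subintervals of $I$ that are neither equal nor adjacent. The omitted terms add up to $O(\sum_{I'}\mu(I')^2)\lessapprox m^{-11/10}$ at every $y$. Thus $\int|H|\,d\nu'\gtrapprox1/m$, and \eqref{sob} gives
\begin{equation}\label{Hlower}
\|H\|_{(m)}^2\gtrapprox t^{-1/2}m^{-101/100}.
\end{equation}

We now expand $\|H\|^2$ and $\|(m/t)H'\|^2$ as sums over pairs $I_1,I_2\in\D_\alpha$. Let $\vartheta=m^{-1/5}$.

\emph{Nearby pairs.} The functions $G_{I'}$ and $(m/t)G_{I'}'$ are $\lessapprox\mu(I')$ pointwise. So by \eqref{horm},
\[
\|H_I\|_{(m)}^2\lessapprox\mu(I)^2\Big(\sum_{I'\subset I}\|G_{I'}\|_{(m)}\Big)^2\lessapprox t^{-1/2}m^{-3+1/10}.
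\]
The $O(m^2\vartheta)$ pairs at distance at most $\vartheta$ therefore contribute $\lessapprox t^{-1/2}m^{-11/10}$.

\emph{Distant pairs.} The remaining pairs give integrals $\int_0^1e^{it\psi(y)}a(y)\,dy$, where $|a|+|a'|\lessapprox1$ and
\[
\psi(y)=\Phi(x_1,y)-\Phi(x_2,y)-\Phi(x_3,y)+\Phi(x_4,y),\qquad x_1,x_2\in I_1,\quad x_3,x_4\in I_2.
\]
These are integrated against a measure of total variation at most $(\sum_I\mu(I)^2)^2\lessapprox m^{-2}$. On its support, $\varrho=|x_1-x_2|+|x_3-x_4|\gg m^{-11/10}$.

Put $B_1=\int_{x_2}^{x_1}\Phi_{xy}\,dx$ and $B_2=\int_{x_4}^{x_3}\Phi_{xy}\,dx$. Then
\[
\psi'=B_1-B_2,\qquad\psi''=s_1B_1-s_2B_2,
\]
where $s_i$ is a value taken by $\partial_y\log|\Phi_{xy}|$ at a point of $I_i$. By \eqref{curv}, $|s_1-s_2|\gtrapprox\vartheta$. Hence $|\psi'|+|\psi''|\gtrapprox\vartheta\varrho$, while $|\psi''|+|\psi'''|\lessapprox\varrho$.

We can thus cut $[0,1]$ into intervals of length $\approx\vartheta$, on each of which one of $|\psi'|$ and $|\psi''|$ is $\gtrapprox\vartheta\varrho$ throughout. By partial integration or by van der Corput's lemma, the whole integral is
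\[
\lessapprox\vartheta^{-1}(t\vartheta\varrho)^{-1/2}\ll t^{-1/2}m^{17/20}.
\]
So the distant pairs contribute $\lessapprox t^{-1/2}m^{-23/20}$.

Altogether $\|H\|_{(m)}^2\lessapprox t^{-1/2}m^{-11/10}$, which contradicts \eqref{Hlower}. \qed

\section{The $L^1$ restriction}\label{sec:L1}
In this section we prove Theorem \ref{L1} with $c=\min\{c_0/7,1/100\}$. Suppose that
\begin{equation}\label{small}
\|f\|_1\le t^{-1/4+c}
\end{equation}
along a subsequence, which we may take to have fixed parity. Let $\epsilon>0$ be a small constant, to be chosen in terms of $M$ and $c$. Take $S$ from Lemma \ref{return}, and put $s_0=S+d_0$. Implied constants do not depend on $\epsilon$ or $S$ unless this is indicated.

\subsection{Non-concentration}
The factor $r^{1/2}$ in the next lemma has the same source as the entropy bound $1/2$ of \cite{AN}, namely the decay of a wave under hyperbolic expansion.

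\begin{lemma}\label{frostman}
Divide $\ell$ into equal intervals of length $r$, where $t^{-1/8}\le r\ll t^{-c}$. If $E$ is a union of $n$ of them, then for large $t$,
\[
\int_E|w|^2\le O(\epsilon)+O_S(nr^{1/2}t^{2c}).
\]
\end{lemma}
\begin{proof}
For each of the $n$ intervals $I$, let $\chi_I$ be a smooth bump at scale $r$ with $1_I\le\chi_I\le1_{3I}$. Let $s=s_0+\log(1/r)$. By Lemma \ref{return},
\[
\int_E|w|^2\le\sum_I\Big|\int\chi_I\,\K_{s_0}w\;\overline{\K_{-s}w}\,dx\Big|+O(\epsilon).
\]
We insert Lemma \ref{kernel}, whose error terms contribute $o(1)$ in total. The term for $I$ is then at most $tr^{1/2}\|w\|_1^2$ times the supremum over $y,y'$ of
\begin{equation}\label{double}
\sum_{\gamma,\gamma'}\Big|\int\chi_I(x)a_{s_0,\gamma}(x,y)\overline{a_{-s,\gamma'}(x,y')}\,e^{-it(d_\gamma(x,y)+d_{\gamma'}(x,y'))}dx\Big|.
\end{equation}

The distance from a fixed point satisfies $d_{xx}=(1-d_x^2)\coth d$ along a geodesic. By \eqref{support}, the phase in each nonzero term has second derivative $\gg1$ on $3I$. So each term is $O_S(t^{-1/2})$.

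Let $x_I\in I$. Since $tr^2\ge t^{3/4}$, repeated partial integration shows that a term is negligible unless
\[
\partial_xd_\gamma(x_I,y)+\partial_xd_{\gamma'}(x_I,y')=O(r).
\]
There are $O_S(1)$ choices for $\gamma$. Once $\gamma$ is chosen, this condition and \eqref{support} place $\gamma'z(y')$ in one of two sectors of angle $O(r)$ with vertex $z(x_I)$, at a distance between $s-S$ and $s+S$ from the vertex. As $re^s=O_S(1)$, each of these regions has diameter $O_S(1)$. So there are $O_S(1)$ choices for $\gamma'$.

Thus \eqref{double} is $O_S(t^{-1/2})$. The lemma follows from \eqref{wsize} and \eqref{small}.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{L1}}
For $1\le j\le\lceil1/(10c)\rceil$, divide $\ell$ into $\lceil t^{jc}\rceil$ equal intervals. Call such an interval $I$ bad if $\int_I|w|^2>t^{3c}|I|^{1/2}$. There are $O(t^{-3c}r^{-1/2})$ bad intervals of a given length $r$. By Lemma \ref{frostman}, the integral of $|w|^2$ over all bad intervals is $O(\epsilon/c)+o(1)$.

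By \eqref{small}, the integral of $|w|^2$ over $\{|w|<t^{1/4-2c}\}$ is $O(t^{-c})$. Let $w_1$ be the restriction of $w$ to the complement of this set and of the bad intervals. Then $\|w-w_1\|^2\ll\epsilon/c$ for large $t$.

Since the bound for $\|\K_{s_0}\|$ does not depend on $S$, Lemma \ref{return} and \eqref{wsize} allow us to fix $\epsilon$ so small that
\[
|\langle\K_{s_0}w_1,w_1\rangle|\gg1.
\]
This fixes $S$, and constants may depend on it from now on.

Let $w_2$ be the restriction of $w_1$ to $\{|w|\le t^{1/4+2c}\}$. Then $\|w_1-w_2\|_1\ll t^{-1/4-2c}$. The kernel of $\K_{s_0}$ is $O(t^{1/2})$, so replacing $w_1$ by $w_2$ changes the inner product by $O(t^{-c})$. By Lemma \ref{kernel}, one of finitely many $\gamma$ satisfies
\begin{equation}\label{sat}
\Big|\int_0^L\!\!\int_0^La_{s_0,\gamma}(x,y)e^{-itd_\gamma(x,y)}\,\overline{v(x)}\,v(y)\,dx\,dy\Big|\gg1,\qquad v=t^{1/4}w_2.
\end{equation}

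We have $\|v\|_\infty\le t^{1/2+2c}$. An interval $I$ with $|I|\gg t^{-1/10}$ either has length $\gg t^{-c}$, or is covered by $O(1)$ of our intervals of length $O(t^c|I|)$. In both cases
\[
\int_I|v|\le t^{2c}\int_I|w_1|^2\ll t^{6c}|I|^{1/2}.
\]

Finally, expand $a_{s_0,\gamma}$ on $[0,L]^2$ in an absolutely convergent Fourier series with a larger period, and rescale to $[0,1]^2$. Each term of the series only multiplies $\bar v(x)$ and $v(y)$ by factors of modulus one. So \eqref{hyp} holds for large $t$, and \eqref{curv} holds by Lemma \ref{phase}. Theorem \ref{osc} bounds the left side of \eqref{sat} by $O(t^{-c_0})$, which is a contradiction. \qed

\section{Application to the number of nodal domains}\label{sec:nodal}
The function $f_\phi$ is real analytic, and by unique continuation it is not identically zero. Let $n(\phi)$ be the number of its sign changes on $\ell$.

\subsection{Sign changes}
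\begin{lemma}\label{signs}
All but $O(T/\log T)$ members of the basis with $T\le t_\phi\le T+1$ satisfy
\[
\|f_\phi\|_1\ll(\log T)^2\Big(\frac{n(\phi)+1}{T}\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
Apply \eqref{band} with $t=T$ and with $q=1$ on $[-1/2,1/2]$. For $|k|\le T/2$, it shows that $u\mapsto\widehat{Ru}(k)$ is a uniformly bounded functional on the span of the eigenfunctions in the window. Hence $\sum_\phi|\hat f_\phi(k)|^2\ll1$. The local Weyl law for eigenfunctions and their gradients \cite{Hor} gives $\sum_\phi\|f_\phi\|^2\ll T$.

We apply Chebyshev's inequality at $O(\log T)$ dyadic values of $V$. After $O(T/\log T)$ eigenfunctions are removed,
\begin{equation}\label{low}
\sum_{|k|\le V}|\hat f_\phi(k)|^2\ll(\log T)^2\min\{V/T,1\}\qquad\text{for all }V\ge1.
\end{equation}

Let $g=\operatorname{sgn}f_\phi$. Then $\|g(\cdot+h)-g\|^2\ll n(\phi)|h|$. Averaging over $|h|\le1/V$ gives
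\begin{equation}\label{high}
\sum_{|k|>V}|\hat g(k)|^2\ll n(\phi)/V.
\end{equation}
Now expand $\|f_\phi\|_1=\langle f_\phi,g\rangle$ by Parseval's identity. Split the frequencies into $|k|\le1$, the dyadic ranges up to $T$, and $|k|>T$. By \eqref{low}, \eqref{high} and Cauchy--Schwarz, each range contributes $\ll(\log T)((n(\phi)+1)/T)^{1/2}$.
\end{proof}

\subsection{Topology of the nodal set}
The following is the argument of \cite{GRS,JZ}, in a form that does not require the fixed set to separate $M$.

\begin{lemma}\label{euler}
We have $N(\phi)\ge\frac12n(\phi)+1-b_1(M)$.
\end{lemma}
\begin{proof}
The nodal set $Z$ is a finite graph. Its vertices have degree at least two, and degree at least four at the critical points of $\phi$ \cite{Cheng}. In particular each component contains a cycle, so $b_0(Z)\le b_1(Z)$. The exact sequence of the pair $(M,Z)$ gives
\[
N(\phi)=\dim H_2(M,Z;\mathbb R)\ge1+b_1(Z)-b_1(M).
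\]

If $\phi$ is odd, every sign change of $f_\phi$ is a vertex of degree at least four. So the number of edges exceeds the number of vertices by at least $n(\phi)$, and $b_1(Z)\ge n(\phi)$.

If $\phi$ is even, $\sigma$ acts on $Z$ with finitely many fixed points, and there are at least $n(\phi)$ of them. The Lefschetz formula gives $n(\phi)\le b_0(Z)+b_1(Z)\le2b_1(Z)$.
\end{proof}

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{polygon}}
\begin{proof}[Proof of Theorem \ref{main}]
The quantum ergodicity theorem in windows of length one \cite[Appendix D]{DG} states that
\[
\sum_{T\le t_\phi\le T+1}\Big|\langle\mathrm{Op}_{1/t_\phi}(a)\phi,\phi\rangle-\int a\,d\omega\Big|=o(T)
\]
for each $a\in C_0^\infty(T^*M)$. By a diagonal argument, we can remove $o(T)$ eigenfunctions from each window so that the rest form a quantum ergodic sequence. We also remove the exceptions in Lemma \ref{signs}.

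For the remaining $\phi$, Theorem \ref{L1} and Lemma \ref{signs} give $n(\phi)\gg T^{1/2+2c}(\log T)^{-4}$. Lemma \ref{euler} then gives $N(\phi)\ge t_\phi^{1/2+c}$ for large $T$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{polygon}]
The reflections in the sides of $\Omega$ generate a cocompact discrete group. By Selberg's lemma, it has a torsion-free, orientation preserving, normal subgroup $\Gamma$ of finite index $m$. The reflection in a side induces an involution $\sigma$ of $M=\Gamma\backslash\mathbb H$ with fixed points.

Neumann and Dirichlet eigenfunctions of $\Omega$ extend by reflection to even and odd eigenfunctions on $M$, respectively. The extension multiplies the number of nodal domains by at most $m$. Complete the normalized extensions to a basis as in Theorem \ref{main}. By Weyl's law they have density $1/m$ in this basis, so the exceptional ones have relative density zero.
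\end{proof}

\begin{thebibliography}{99}
\bibitem{AN} N. Anantharaman and S. Nonnenmacher, \emph{Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold}, Ann. Inst. Fourier 57 (2007).
\bibitem{BS} E. Bogomolny and C. Schmit, \emph{Percolation model for nodal domains of chaotic wave functions}, Phys. Rev. Lett. 88 (2002).
\bibitem{Bou} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. 112 (2010).
\bibitem{BD} J. Bourgain and S. Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. 27 (2017).
\bibitem{Cheng} S.-Y. Cheng, \emph{Eigenfunctions and nodal sets}, Comment. Math. Helv. 51 (1976).
\bibitem{CTZ} H. Christianson, J. Toth and S. Zelditch, \emph{Quantum ergodic restriction for Cauchy data: interior QUE and restricted QUE}, Math. Res. Lett. 20 (2013).
\bibitem{CD} A. Cohen and S. Dyatlov, \emph{Nonlinear uncertainty principle}, arXiv:2610.37549.
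\bibitem{DG} S. Dyatlov and C. Guillarmou, \emph{Microlocal limits of plane waves and Eisenstein functions}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).
\bibitem{DZ} S. Dyatlov and J. Zahl, \emph{Spectral gaps, additive energy, and a fractal uncertainty principle}, Geom. Funct. Anal. 26 (2016).
\bibitem{GRS} A. Ghosh, A. Reznikov and P. Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal. 23 (2013).
\bibitem{He} W. He, \emph{Orthogonal projections of discretized sets}, J. Fractal Geom. 7 (2020).
\bibitem{Hor} L. H\"ormander, \emph{The spectral function of an elliptic operator}, Acta Math. 121 (1968).
\bibitem{JJ} S. Jang and J. Jung, \emph{Quantum unique ergodicity and the number of nodal domains of eigenfunctions}, J. Amer. Math. Soc. 31 (2018).
\bibitem{Jung} J. Jung, \emph{Quantitative quantum ergodicity and the nodal domains of Hecke--Maass cusp forms}, Comm. Math. Phys. 348 (2016).
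\bibitem{JZ} J. Jung and S. Zelditch, \emph{Number of nodal domains and singular points of eigenfunctions of negatively curved surfaces with an isometric involution}, J. Differential Geom. 102 (2016).
\bibitem{Ki} H. Ki, \emph{$L^4$-norms and sign changes of Maass forms}, Ann. of Math. 204 (2026).
\bibitem{Lin} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. 163 (2006).
\bibitem{Shm} P. Shmerkin, \emph{A non-linear version of Bourgain's projection theorem}, J. Eur. Math. Soc. 25 (2023).
\bibitem{Zel} S. Zelditch, \emph{Logarithmic lower bound on the number of nodal domains}, J. Spectr. Theory 6 (2016).
\bibitem{Zenz} P. Zenz, \emph{Quantitative nodal domain count for Maass forms}, arXiv:2610.31857.
\bibitem{Zw} M. Zworski, \emph{Semiclassical analysis}, Amer. Math. Soc., 2012.
\end{thebibliography}
\end{document}
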